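\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title{A rapidly convergent Borel series is determined by its values on an arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\begin{abstract}
We find the exact rate of rational approximation in a plane domain at which non-polar sets become sets of uniqueness. This settles Carleman's problem on Borel series that vanish on an arc. We also find the thresholds for a Borel series to be determined on an arbitrary non-polar set, or by its Taylor coefficients at one point.
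\end{abstract}

\maketitle
\footnotetext{2020 Mathematics Subject Classification 30D60, 30B99, 31A15, 41A20}

\section{Introduction}

A \emph{Borel series} is a series of the form
\begin{equation}\label{borel}
f(z)=\sum_{n=1}^\infty\frac{A_n}{z-z_n},\qquad \sum_{n=1}^\infty|A_n|<\infty,
\end{equation}
where the $z_n$ are distinct points of $\CC$, possibly everywhere dense. It is \emph{nontrivial} if some $A_n\neq0$. Its \emph{zero set} consists of the points $z\notin\{z_1,z_2,\dots\}$ at which the partial sums $f_n(z)$ tend to $0$. Borel \cite{Bo} discovered that such series have unique continuation properties when the $A_n$ are extremely small. On the other hand, Wolff \cite{Wo} found a nontrivial one that vanishes outside a disc.

Carleman \cite{Ca} took up the problem of how fast the coefficients must decrease in order that two series which converge uniformly to the same function on an arc be identical. He showed that $|A_n|\le\exp(-Cn\log n)$, with a suitable $C$, is enough. Denjoy \cite{De} showed that $|A_n|\le\exp(-n^{1/2-\delta})$ is not; the gap between the two results is pointed out in \cite{Ga}. Beurling \cite{Be} lowered the sufficient condition to geometric decay. The geometric rate also appears in Gonchar's theorem \cite{Go}: a nonzero continuous function on an interval, whose best uniform rational approximations $\rho_n$ satisfy $\liminf\rho_n^{1/n}<1$, has a polar zero set. We refer to \cite{RS} for the history of the subject.

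By a \emph{rate} we mean a nonincreasing sequence $\eps=(\eps_n)$ in $(0,1)$ that tends to $0$. Let $\BB(\eps)$ be the class of series \eqref{borel} with $\sum_{k\ge n}|A_k|\le\eps_n$ for all $n$. Sibilev found that Wolff's phenomenon is governed by the condition
\begin{equation}\label{L}
\sum_{n=1}^\infty\frac{\log(1/\eps_n)}{n^2}=\infty .
\end{equation}
We phrase his result in terms of tails rather than individual coefficients.

\begin{theorem}[Sibilev, \cite{Si}]\label{thmS}
Condition \eqref{L} holds if and only if no nontrivial series in $\BB(\eps)$ with a bounded sequence of poles vanishes in a neighborhood of infinity.
\end{theorem}

Here the series vanishes on an open set free of poles. In Carleman's problem the poles may accumulate at every point of the arc, and to our knowledge the range between \eqref{L} and geometric decay has remained open. It contains, for instance, $\eps_n=\exp(-n/\log n)$, $n\ge3$.

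Our main result concerns arbitrary rational functions. It gives a conclusion like Gonchar's under Sibilev's condition. We write $\lambda$ for area measure.

\begin{theorem}\label{thmA}
Let $\eps$ be a rate that satisfies \eqref{L}. Let $f$ be a measurable function on a domain $D\subseteq\CC$, and let $r_n$ be rational functions of degree at most $n$ such that
$$
\lambda\{z\in D: |r_n(z)-f(z)|>\eps_n\}\le\eps_n
$$
for all large $n$. Then either $f=0$ almost everywhere in $D$, or the set
$$
\{z\in D: |r_n(z)|\le\eps_n\ \text{for all large } n\}
$$
is polar.
\end{theorem}

Nothing is assumed about the location of the poles or the regularity of $\eps$. The conclusion fails for every rate that violates \eqref{L}, see Section \ref{secEx}. From Theorem \ref{thmA} we obtain a complete answer to Carleman's problem. The uniqueness part of Theorem \ref{thmS} is contained in it.

\begin{theorem}\label{thmB}
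For a rate $\eps$ the following are equivalent:\\
(1) Condition \eqref{L} holds.\\
(2) No nontrivial series in $\BB(\eps)$ converges uniformly to $0$ on an arc.\\
(3) The zero set of a nontrivial series in $\BB(\eps)$ never contains a compact set of positive analytic capacity.\\
If \eqref{L} holds and $\sum\eps_n^s<\infty$ for all $s>0$, then these zero sets have Hausdorff dimension $0$.
\end{theorem}

One might expect the zero sets to be polar. This turns out to require a much stronger condition, which fails even for Carleman's rate $\exp(-Cn\log n)$.

\begin{theorem}\label{thmC}
For a rate $\eps$ the following are equivalent:\\
(1) $\sum_{n}1/\log(1/\eps_n)<\infty$.\\
(2) No nontrivial series in $\BB(\eps)$ converges uniformly to $0$ on a non-polar compact set.\\
(3) The zero set of every nontrivial series in $\BB(\eps)$ is polar.
\end{theorem}

Section 2 contains the facts that we use from potential theory and about Cauchy transforms. Theorem \ref{thmA} and the positive parts of Theorems \ref{thmB} and \ref{thmC} are proved in Section 3. The method is that of length and area, in the tradition of \cite{Be}: we add up the moduli of condensers bounded by lemniscates of the $r_n$. These condensers are not nested, and the main point is to control their overlaps. The counterexamples are in Section 4. In Section 5 we find the critical geometric rate at which a Borel series is determined by its Taylor coefficients at a point. Section 6 has two applications and some questions.

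\section{Preliminaries}

We write $B(a,r)$ for an open disc. The letter $C$ denotes constants whose value may change.

\subsection{Polar sets}
The energy of a compactly supported probability measure $\nu$ is
$$
I(\nu)=\iint\log\frac1{|z-w|}\,d\nu(z)\,d\nu(w).
$$
The logarithmic capacity $\capa E$ of a Borel set $E$ is the supremum of $e^{-I(\nu)}$ over such measures with support in $E$. The set $E$ is \emph{polar} if $\capa E=0$. The following facts are classical, see \cite{AH,La,Ra}.

\begin{proposition}\label{polar}
1) Countable unions of polar Borel sets are polar, and polar sets have Hausdorff dimension $0$.\\
2) If compact sets $K_j$ decrease to $K$, then $\capa K_j\to\capa K$.\\
3) If $0<t_n<1$ and $\sum1/\log(1/t_n)<\infty$, then the set of points that lie in infinitely many of the discs $B(a_n,t_n)$ is polar.\\
4) Let $K$ be a compact subset of a bounded open set $G$. If there are Lipschitz functions $w_k$ with $w_k=1$ on $K$ and $w_k\to0$ in $W^{1,2}(G)$, then $K$ is polar.
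\end{proposition}

\subsection{Cauchy transforms}
If $G$ is bounded, then $\int_G|z-a|^{-1}d\lambda(z)$ is bounded uniformly in $a$. So every Borel series converges in $L^1_{\rm loc}(\CC)$, and for a series in $\BB(\eps)$ we have
\begin{equation}\label{L1}
\|f-f_n\|_{L^1(G)}\le C\eps_n,\qquad \frac{\partial f}{\partial\bar z}=\pi\sum_nA_n\delta_{z_n}.
\end{equation}
In particular, if $f$ agrees almost everywhere in an open set with a holomorphic function, then $A_n=0$ for all $z_n$ in that set.

Every arc, and more generally every continuum with more than one point, has positive analytic capacity. The next theorem combines Tolsa's description of analytic capacity \cite{To} with the weak type estimate of Nazarov, Treil and Volberg \cite{NTV}.

\begin{theorem}\label{tolsa}
A compact set of positive analytic capacity carries a nonzero positive measure $\nu$ such that $\nu(B(z,r))\le r$ for all discs, and
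$$
\nu\Big\{z:\Big|\sum_k\frac{b_k}{z-a_k}\Big|>t\Big\}\le\frac Ct\sum_k|b_k|
$$
for all finite sums and all $t>0$.
\end{theorem}

Such a measure gives no mass to sets of dimension $0$, hence none to polar sets.

\subsection{Two elementary lemmas}
Given a rate $\eps$ and $i\ge1$, we denote by $n_i$ the least $n$ with $\eps_n\le e^{-i}$.

\begin{lemma}\label{series}
1) If \eqref{L} holds, then $\sum_i1/n_i=\infty$.\\
2) If $d_i>0$ is nondecreasing and $\sum1/d_i=\infty$, then $\sum_j10^j/d_{10^j}=\infty$, and $\sum_i1/(d_i+Mi)=\infty$ for every $M>0$.
\end{lemma}

\begin{proof}
For 1), use $\log(1/\eps_n)\le1+\#\{i:n_i\le n\}$ and $\sum_{n\ge m}n^{-2}\le2/m$. Part 2) follows from Cauchy's condensation test, since $\sum x_j=\infty$ implies $\sum x_j/(1+Mx_j)=\infty$ for positive $x_j$.
\end{proof}

\begin{lemma}\label{runge}
Let $g$ be holomorphic near a compact set $X$. Then there are an integer $M$ and rational functions $g_i$ of degree at most $Mi$ such that $|g-g_i|\le C2^{-i}$ on $X$.
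\end{lemma}

\begin{proof}
Write $g|_X$ as a Cauchy integral over a cycle at distance $d>0$ from $X$. Cut the cycle into $M$ arcs of diameter at most $d/2$. On each arc fix a point $a$, and replace $1/(z-\zeta)$ by $\sum_{p<i}(\zeta-a)^p/(z-a)^{p+1}$.
\end{proof}

\section{Uniqueness for limits of rational functions}

We first attach a cut-off function to a rational function. Its Dirichlet integral has the order given by the length--area principle. In addition it has a pointwise gradient bound, however close the zeros and the poles are to each other.

\begin{lemma}\label{cutoff}
Let $R$ be a nonconstant rational function of degree at most $m$, and let $0<\delta<e^{-4}$. There are a Lipschitz function $u:\CC\to[0,1]$ and an open set $V$ with $\lambda(V)\le2\pi m\delta$ such that\\
1) $u=1$ on $\{|R|\le\delta^{1/2}\}$, and $u=0$ on $\{|R|\ge\delta^{1/4}\}\setminus V$;\\
2) $\nabla u=0$ almost everywhere outside $V\cup\{\delta^{1/2}<|R|<\delta^{1/4}\}$;\\
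3) $|\nabla u|\le2m/\delta$ almost everywhere, and $\int|\nabla u|^2d\lambda\le16\pi m/\log(1/\delta)$.
\end{lemma}

\begin{proof}
Put $\ell=\log(1/\delta)$ and $\tau(t)=\min(1,\max(t,0))$. Let $d(z)$ be the distance from $z$ to the set of finite zeros and poles of $R$. This set has at most $2m$ points. Define $V=\{d<\delta^{1/2}\}$ and
$$
\chi=\tau\Big(\frac4\ell\log\frac1{|R|}-1\Big),\qquad
\psi=\tau\Big(\frac2\ell\log\frac1d-1\Big),\qquad u=\max(\chi,\psi).
$$
Since $\psi=0$ outside $V$, statements 1) and 2) hold.

The function $R$ takes each value at most $m$ times, so
$$
\int|\nabla\chi|^2d\lambda\le m\,\frac{16}{\ell^2}\int_{\delta^{1/2}<|w|<\delta^{1/4}}\frac{d\lambda(w)}{|w|^2}=\frac{8\pi m}\ell .
$$
The function $\psi$ is the maximum of at most $2m$ radial functions, each with Dirichlet integral $4\pi/\ell$. This gives the integral bound in 3).

Finally, $u=1$ where $d\le\delta$. Where $d>\delta$ we have $|\nabla\psi|\le1/\delta$ and $|\nabla\chi|\le|R'/R|\le2m/\delta$.
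\end{proof}

It is convenient to index the approximants by their accuracy rather than by their degree.

\begin{proposition}\label{key}
Let $0<q<1$, and let $d_i$ be a nondecreasing sequence of positive integers with $\sum1/d_i=\infty$. Let $f$ be measurable on a domain $D$, and let $R_i$ be rational functions of degree at most $d_i$ such that
$$
\lambda\{z\in D:|R_i(z)-f(z)|>q^i\}\le q^i
$$
for large $i$. If $E=\{z\in D:|R_i(z)|\le q^i\text{ for all large }i\}$ is non-polar, then $f=0$ almost everywhere in $D$.
\end{proposition}

\begin{proof}
The set $E$ is a countable union of compact sets, on each of which $|R_i|\le q^i$ from some fixed index on. Let $K$ be a non-polar one among them. Suppose that $f$ does not vanish almost everywhere. Choose a smoothly bounded domain $G\Subset D$ containing $K$, and $c>0$, such that $F=\{z\in G:|f(z)|\ge c\}$ has positive area.

Put
$$
S_j=R_{10^j},\qquad m_j=d_{10^j},\qquad\delta_j=q^{10^j},\qquad a_j=\frac{\log(1/\delta_j)}{m_j}.
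$$
Then $\delta_{j+1}=\delta_j^{10}$, and $\sum a_j=\infty$ by Lemma \ref{series}. Let $J=\{j\ge j_0:a_j\ge2^{-j}\}$, where $j_0$ is so large that all the estimates below hold. We still have $\sum_{j\in J}a_j=\infty$, and $m_j\le20^j\log(1/q)$ for $j\in J$. From now on all indices belong to $J$.

The function $S_j$ is nonconstant, since $|S_j|\le\delta_j$ on $K$ while $|S_j|\ge c/2$ somewhere on $F$. Apply Lemma \ref{cutoff} to $S_j$, $m_j$, $\delta_j$ to obtain $u_j$ and $V_j$. Set
\begin{align*}
L_j&=\{z\in G:\tfrac12\delta_j^{1/2}<|f(z)|<2\delta_j^{1/4}\},\\
W_j&=G\cap\big(V_j\cup\{|S_j-f|>\delta_j\}\big).
\end{align*}
Then $u_j=1$ on $K$, $u_j=0$ on $F\setminus W_j$, and $\nabla u_j=0$ almost everywhere on $G\setminus(L_j\cup W_j)$. By the bound for $m_j$,
\begin{equation}\label{three}
\lambda(W_j)\le\delta_j^{1/2},\qquad|\nabla u_j|\le\delta_j^{-2},\qquad\int|\nabla u_j|^2d\lambda\le\frac{16\pi}{a_j}.
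\end{equation}

The sets $L_j$ are pairwise disjoint, because $2\delta_{j+1}^{1/4}<\frac12\delta_j^{1/2}$. Put $W_j^*=\bigcup_{i>j}W_i$. The sets $W_j\setminus W_j^*$ are pairwise disjoint too. Moreover $\lambda(W_j^*)\le2\delta_j^5$, and hence by \eqref{three}
\begin{equation}\label{overlap}
\int_{W_j^*}|\nabla u_j|^2d\lambda\le2\delta_j .
\end{equation}

Given $k$, choose a finite set $J_k\subset J\cap[k,\infty)$ with $s_k=\sum_{j\in J_k}a_j\ge k$, and define
$$
w_k=\frac1{s_k}\sum_{j\in J_k}a_ju_j .
$$
Almost everywhere in $G$ we have
$$
|\nabla w_k|\le\frac1{s_k}\sum_{j\in J_k}a_j|\nabla u_j|\big(\mathbf 1_{L_j}+\mathbf 1_{W_j\setminus W_j^*}+\mathbf 1_{W_j^*}\big).
$$
This is a sum of three sums. In each of the first two, the terms are carried by disjoint sets. To the third we apply the triangle inequality and \eqref{overlap}. The result is
$$
\|\nabla w_k\|_{L^2(G)}\le\frac2{s_k}\Big(\sum_{j\in J_k}16\pi a_j\Big)^{1/2}+\sqrt{2\delta_k}\le8\sqrt{\pi/k}+\sqrt{2\delta_k}.
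$$
Also $0\le\int_Fw_k\,d\lambda\le\delta_k^{1/2}$. As $G$ is connected and $\lambda(F)>0$, Poincar\'e's inequality shows that $w_k\to0$ in $W^{1,2}(G)$. But $w_k=1$ on $K$. By Proposition \ref{polar} 4), $K$ is polar, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Apply Proposition \ref{key} with $R_i=r_{n_i}$, $d_i=n_i$ and $q=1/e$. This is permitted by Lemma \ref{series} 1).
\end{proof}

We turn to Borel series. It costs nothing to compare the sum with an arbitrary holomorphic function instead of $0$.

\begin{proposition}\label{coinc}
Assume \eqref{L}, and let \eqref{borel} belong to $\BB(\eps)$. Let $g$ be holomorphic in a domain $D$ which contains a point $z_k$ with $A_k\ne0$. Let $Z$ be the set of $z\in D\setminus\{z_1,z_2,\dots\}$ at which $f_n(z)\to g(z)$.\\
1) Every compact subset of $Z$ has analytic capacity $0$.\\
2) Suppose that $\sum\eps_n^{1/4}<\infty$, and let $\Lambda$ be the set of points lying in infinitely many of the discs $B(z_n,\eps_n^{1/2})$. Then $Z\setminus\Lambda$ is polar.\\
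3) If $\sum\eps_n^s<\infty$ for all $s>0$, then $Z$ has Hausdorff dimension $0$.
\end{proposition}

\begin{proof}
We claim that
$$
E=\{z\in D:|f_{n_i}(z)-g(z)|\le e^{-i/4}\text{ for all large }i\}
$$
is polar. If not, choose a domain $G\Subset D$ that contains $z_k$ and a non-polar part of $E$. Take $g_i$ from Lemma \ref{runge} with $X=\overline G$, and put $R_i=f_{n_i}-g_i$. Its degree is at most $d_i=n_i+Mi$, and $\sum1/d_i=\infty$ by Lemma \ref{series}. By \eqref{L1},
$$
\|R_i-(f-g)\|_{L^1(G)}\le C2^{-i}.
$$
In view of Chebyshev's inequality, Proposition \ref{key} applies to $f-g$ on $G$ with $q=9/10$. Thus $f=g$ almost everywhere in $G$, and so $A_k=0$. This contradiction proves the claim.

1) Suppose that a compact set $K\subset Z$ has positive analytic capacity, and take $\nu$ as in Theorem \ref{tolsa}. For all $m>n_i$,
$$
\nu\{|f_m-f_{n_i}|>e^{-i/4}\}\le Ce^{-3i/4}.
$$
Since $f_m\to g$ on $K$, Fatou's lemma allows us to replace $f_m$ by $g$. By the Borel--Cantelli lemma, $\nu$-almost every point belongs to $E$. This is impossible, since $E$ is polar.

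2) If $z\in Z\setminus\Lambda$, then for all large $n$
$$
|g(z)-f_n(z)|\le\sum_{l>n}\eps_l^{1/2}\le\eps_n^{1/4}\sum_{l>n}\eps_l^{1/4}\le\eps_n^{1/4}.
$$
Hence $z\in E$.

3) In this case the discs that define $\Lambda$ show that it has dimension $0$. Now use 2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The implication (1) $\Rightarrow$ (3) and the last assertion are Proposition \ref{coinc} with $D=\CC$ and $g=0$. Arcs have positive analytic capacity, so (3) $\Rightarrow$ (2). Example \ref{ex1} below gives (2) $\Rightarrow$ (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Assume (1). By monotonicity, $\log(1/\eps_n)/n\to\infty$. So \eqref{L} holds and Proposition \ref{coinc} 2) applies. The set $\Lambda$ is polar by Proposition \ref{polar} 3), and (3) follows. The implication (3) $\Rightarrow$ (2) is trivial, and Example \ref{ex2} below gives (2) $\Rightarrow$ (1).
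\end{proof}

\begin{remark}
Take two series in $\BB(\eps)$, possibly with different poles. Interlace their terms, and collect each common pole at its first occurrence. Half their difference then belongs to the class with rate $(\eps_{\lceil n/2\rceil})$, and this rate inherits \eqref{L}. So under \eqref{L} two series that converge to the same values on an arc are identical.
\end{remark}

\section{Two examples}\label{secEx}

The first example is the necessity part of Theorem \ref{thmS}. We include a construction in order to cover every rate. The idea of sweeping masses onto larger and larger circles is classical, cf. \cite{RS,Si}.

\begin{example}\label{ex1}
Suppose that \eqref{L} fails. Define $1=t_0<t_1<\cdots$ by
$$
(t_{j-1}/t_j)^{2^{j-1}}=8^{-j}\eps_{2^{j+1}} .
$$
By monotonicity $\sum_j2^{-j}\log(1/\eps_{2^j})<\infty$, so $t_j$ has a finite limit $t$.

We construct measures $\sigma_j$ on $\{|z|\le t_j\}$, with $\|\sigma_j\|\le3$, that annihilate $z^p$ for $0\le p<2^j$. Let $\sigma_0$ have mass $1$ at $0$ and mass $-1$ at $1$. Given $\sigma_{j-1}$, put $N=2^j$. Let $\mu_j$ be the measure that has, at each point $\zeta$ with $\zeta^N=t_j^N$, the mass
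$$
-\frac1N\sum_{p=N/2}^{N-1}\zeta^{-p}\int z^p\,d\sigma_{j-1}.
$$
Then $\sigma_j=\sigma_{j-1}+\mu_j$ annihilates $z^p$ for $0\le p<N$, and
$$
\|\mu_j\|\le\frac N2\Big(\frac{t_{j-1}}{t_j}\Big)^{N/2}\|\sigma_{j-1}\|\le\frac32\,4^{-j}\eps_{2^{j+1}} .
$$
These bounds add up to at most $1/2$, so the induction continues.

Give the atoms of $\sigma_0$ the numbers $1,2$, and those of $\mu_j$ the numbers $2^j+1,\dots,2^{j+1}$. Write $\frac13\eps_2\lim\sigma_j=\sum A_n\delta_{z_n}$. The corresponding Borel series is nontrivial and belongs to $\BB(\eps)$. All the moments $\sum A_nz_n^p$ vanish, so it converges uniformly to $0$ on $\{|z|\ge t+1\}$.
\end{example}

This also shows that Theorem \ref{thmA} is sharp. Apply the example to the rate $(\eps_n^2)$, multiply the series by a small constant, and take $r_n=f_n$ and $D=B(0,t+2)$. The approximation hypothesis follows from \eqref{L1}, and $|r_n|\le\eps_n$ on the circle $|z|=t+1$.

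The second example rests on the fact that a pole with a small residue is accompanied by a zero.

\begin{lemma}\label{step}
Let $0<a_k\le2^{-k}$ and $\sum1/\log(1/a_k)=\infty$. Let $U\subset B(0,1/2)$ be open with $\capa U>1/4$, and let $h\not\equiv0$ be a rational function with $|h|<t$ on $U$. For every large $N$ there are a nonempty finite set $J$ of integers greater than $N$, distinct points $z_k\in U$ $(k\in J)$, and an open set $U'\Subset U$ with $\capa U'>1/4$, such that on $\overline{U'}$
$$
\Big|h(z)+\sum_{k\in J}\frac{a_k}{z-z_k}\Big|<\frac t2,\qquad\sum_{k\in J}\frac{a_k}{|z-z_k|}<2t .
$$
\end{lemma}

\begin{proof}
Removing the finitely many zeros of $h$ does not change the capacity of $U$. By mollification we find a probability measure $\nu$, with bounded density and compact support in $U\setminus\{h=0\}$, such that $I(\nu)<\log4$. The constants below may depend on $\nu$ and $h$, but not on $N$.

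Put $\ell_k=\log(1/a_k)$. Choose $M$ with $s=\sum_{N<k\le M}1/\ell_k\ge N$, and let $p_k=1/(s\ell_k)$. Take independent random points $\zeta_k$, $N<k\le M$, with distribution $\nu$. Call $k$ \emph{bad} if $|\zeta_k-\zeta_l|<3\sqrt{a_l}$ for some $l\ne k$. For each $k$ this has probability at most $C2^{-N}$. Set
$$
b=\sum_{k\text{ bad}}p_k,\qquad\mathcal E=\sum_{k\ne l}p_kp_l\log\frac1{|\zeta_k-\zeta_l|}.
$$
All terms here are nonnegative, and the expectation of $\mathcal E+Nb$ is at most $I(\nu)+CN2^{-N}$. Fix an outcome for which $\mathcal E+Nb$ does not exceed this number. Then $b=O(1/N)$ and $\mathcal E\le I(\nu)+o(1)$.

Let $J$ consist of the indices that are not bad, and put $U'=\bigcup_{k\in J}B(\zeta_k,a_k^2)$. For distinct $k,l\in J$ we have
\begin{equation}\label{sep}
|\zeta_k-\zeta_l|\ge3\max(\sqrt{a_k},\sqrt{a_l}).
\end{equation}
So the discs are disjoint, and $U'\Subset U$ for large $N$. Spread the mass $p_k/(1-b)$ uniformly over the circle $|z-\zeta_k|=a_k^2/2$, for each $k\in J$. Since $\log(2/a_k^2)\le3\ell_k$, the resulting probability measure has energy at most
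$$
(1-b)^{-2}(\mathcal E+3/s)\le I(\nu)+o(1).
$$
Hence $\capa U'>1/4$ for large $N$.

Define $z_k=\zeta_k+a_k/h(\zeta_k)$. For large $N$ these points lie in $U$, and they are distinct by \eqref{sep}. Let $k\in J$ and $|z-\zeta_k|\le a_k^2$. Then
$$
\frac{a_k}{z-z_k}=\frac{-h(\zeta_k)}{1-h(\zeta_k)(z-\zeta_k)/a_k}=-h(z)+O(a_k).
$$
For the other $l\in J$, \eqref{sep} gives $|z-z_l|\ge\sqrt{a_l}$. The moduli of their terms therefore add up to $O(2^{-N/2})$. Both inequalities follow.
\end{proof}

\begin{example}\label{ex2}
Suppose that $\sum1/\log(1/\eps_n)=\infty$, and put $a_k=2^{-k}\eps_k$. Then $\sum_{k\ge n}a_k\le\eps_n$, and $\sum1/\log(1/a_k)=\infty$ by Lemma \ref{series} 2). Start with $U_0=B(0,1/2)$ and $h_0=a_1/(z-2)$. Apply Lemma \ref{step} repeatedly, each time with $N$ beyond all the indices already used. We obtain open sets $U_{j+1}\Subset U_j$ of capacity greater than $1/4$, and functions
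$$
h_{j+1}=h_j+\sum_{k\in J_j}\frac{a_k}{z-z_k},\qquad|h_j|<2^{-j}\ \text{ on }U_j .
$$
The new poles lie in $U_j$, where $h_j$ is bounded, so all poles are distinct. Numbering the terms consecutively, we get a nontrivial series in $\BB(\eps)$.

By Proposition \ref{polar} 2), the compact set $K=\bigcap_j\overline{U_j}$ has capacity at least $1/4$. On $K$ the moduli of the terms with $k\in J_j$ add up to less than $2^{1-j}$, and $h_j\to0$. So the series converges absolutely and uniformly to $0$ on $K$.
\end{example}

\section{Uniqueness at a single point}

Borel also considered determination by the derivatives at one point. Here the distance from that point to the poles must enter. Fix $\alpha,c>0$, and consider series \eqref{borel} such that, for some $C$,
\begin{equation}\label{jet}
|z_n|\ge C^{-1}n^{-\alpha},\qquad|A_n|\le Ce^{-cn}.
\end{equation}
All termwise derivatives then converge at the origin. We call the series \emph{flat} if they all vanish there, that is, if $\sum_nA_nz_n^{-p}=0$ for every integer $p\ge1$.

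To find the critical value of $c$ we need the length--area inequality with its exact constant. Let $\sigma$ be spherical area, normalized to have total mass $1$, and put $\Phi(x)=\log\frac x{1-x}$.

\begin{lemma}\label{iso}
Let $R$ be a nonconstant rational function of degree at most $n$, and put $a(t)=\sigma\{|R|<e^t\}$. If $t_1<t_2$, then
$$
\Phi(a(t_2))-\Phi(a(t_1))\ge2(t_2-t_1)/n .
$$
\end{lemma}

\begin{proof}
We use the round metric of total area $1$. For all but finitely many $t$, the set $\{|R|=e^t\}$ is a union of smooth closed curves, of total length $l(t)$ say. The integral of $|\nabla\log|R||$ over it is $2\pi\deg R$, and the integral of the reciprocal is $a'(t)$. So $l^2\le2\pi na'$ by the Cauchy--Schwarz inequality. The isoperimetric inequality on the sphere reads $l^2\ge4\pi a(1-a)$. Hence the increasing function $\Phi\circ a$ has derivative at least $2/n$.
\end{proof}

\begin{theorem}\label{thmD}
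If $c>\alpha$, then every flat series satisfying \eqref{jet} is trivial. If $c<\alpha$, then there is a nontrivial flat series satisfying \eqref{jet}.
\end{theorem}

\begin{proof}
Let $c>\alpha$ and choose $\alpha<\beta<\kappa<c$. Suppose that $f$ is flat and nontrivial. By flatness, for every $P\ge1$,
$$
f_n(z)=\sum_{k\le n}\frac{A_k(z/z_k)^P}{z-z_k}+\sum_{p=0}^{P-1}\sum_{k>n}\frac{A_k}{z_k}\Big(\frac z{z_k}\Big)^p .
$$
Let $n$ be large, $|z|\le n^{-\beta}$, and $P=\lceil4cn/((\beta-\alpha)\log n)\rceil$. For $k\le n$ we have $|z/z_k|\le n^{-(\beta-\alpha)/2}$, so the first sum is $O(n^\alpha e^{-2cn})$. For $k>n$ and $p<P$ we have
$$
|z/z_k|^p\le(k/n)^{\alpha P}\le e^{c(k-n)/2},
$$
because $P=o(n)$. It follows that
\begin{equation}\label{small}
|f_n(z)|\le Cn^{1+\alpha}e^{-cn}\qquad(|z|\le n^{-\beta}).
\end{equation}

Put $\eta_n=e^{-(c-\kappa)n/2}$. Since $\int|z-a|^{-1}d\sigma(z)$ is bounded in $a$, we have $\int|f-f_n|\,d\sigma\le Ce^{-cn}$. Therefore
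\begin{equation}\label{cheb}
\sigma\{|f-f_n|>\eta_ne^{-\kappa n}\}\le C\eta_n .
\end{equation}
Let $b_n=\sigma\{|f|<e^{-\kappa n}\}$. By \eqref{small} and \eqref{cheb}, and because $f$ does not vanish almost everywhere, there is $c_0>0$ such that for large $n$
\begin{equation}\label{bn}
c_0n^{-2\beta}\le b_n\le1-c_0 .
\end{equation}

Apply Lemma \ref{iso} to $f_n$, with $e^{t_1}=e^{-\kappa n}(e^{-\kappa}+\eta_n)$ and $e^{t_2}=e^{-\kappa n}(1-\eta_n)$. By \eqref{cheb}, $a(t_1)\ge b_{n+1}-C\eta_n$ and $a(t_2)\le b_n+C\eta_n$. Using \eqref{bn} to bound $\Phi'$, we get
$$
\Phi(b_n)-\Phi(b_{n+1})\ge\frac{2\kappa}n-Cn^{2\beta}\eta_n .
$$
The last terms are summable. Hence $b_n\le Cn^{-2\kappa}$, which contradicts \eqref{bn}.

For the second assertion we use the classical device of taking residues of the reciprocal of an entire function. Let
$$
F(w)=\prod_{j=1}^\infty\Big(1-\big(w/j^{2\alpha}\big)^j\Big),
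$$
and let $|w|=x^{2\alpha}$ with $x\ge1$. For $j>x$ we have $(x/j)^j\le e^{x-j}$, and for $j<x$ we have $(x/j)^j\ge1+x-j$. So the product of the factors with $|j-x|\ge1/2$ has modulus at least
$$
\exp\Big(2\alpha\sum_{j\le x-1/2}j\log\frac xj-O(x)\Big)=\exp\Big(\frac{\alpha x^2}2-O(x)\Big).
$$
The zeros $w_n$ of $F$ are simple; list them by nondecreasing modulus. If $|w_n|=k^{2\alpha}$, then $n=k^2/2+O(k)$. Taking $x=k$ we find
$$
|w_n|\le Cn^\alpha,\qquad|F'(w_n)|\ge\exp\big(\alpha n-O(\sqrt n)\big).
$$
Taking $x=k+1/2$ and letting $k\to\infty$, we see from the residue theorem that $\sum_nw_n^p/F'(w_n)=0$ for all $p\ge0$. So $z_n=1/w_n$ and $A_n=1/F'(w_n)$ define a nontrivial flat series. It satisfies \eqref{jet} for every $c<\alpha$.
\end{proof}

\section{Final remarks and open problems}

In Wolff's example the sum continues analytically to a region that contains the poles. Under \eqref{L} this cannot happen, even if the continuation starts from an arc.

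\begin{proposition}
Assume \eqref{L}. Suppose that a series in $\BB(\eps)$ converges on an arc in a domain $D$, and that its sum on this arc is the restriction of a function holomorphic in $D$. Then $A_n=0$ whenever $z_n\in D$.
\end{proposition}

\begin{proof}
This follows at once from Proposition \ref{coinc} 1).
\end{proof}

Borel series also govern the eigenvalues of rank one perturbations of diagonal operators.

\begin{proposition}
Assume \eqref{L}, and that $\sum\eps_n^s<\infty$ for all $s>0$. Let $(z_n)$ be a bounded sequence of distinct points, and let $u,v\in\ell^2$ satisfy $\sum_{k\ge n}|u_kv_k|\le\eps_n$. Then the eigenvalues of the operator $Tx=(z_nx_n)_n+\langle x,v\rangle u$ on $\ell^2$ form a set of Hausdorff dimension $0$.
\end{proposition}

\begin{proof}
Let $Tx=zx$ with $x\ne0$ and $z\notin\{z_1,z_2,\dots\}$. Then $x_n=\langle x,v\rangle u_n/(z-z_n)$, so $\langle x,v\rangle\ne0$ and $\sum u_n\bar v_n/(z-z_n)=1$. In particular this series is nontrivial. Apply Proposition \ref{coinc} 3) with $D=\CC$ and $g=1$.
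\end{proof}

Theorem \ref{thmD} identifies the critical constant, but does not decide the critical case.\\
\textbf{Problem 1}. Is there a nontrivial flat series satisfying \eqref{jet} with $c=\alpha$?

A rate may satisfy \eqref{L} and yet decrease very slowly over long stretches. For such rates our control of the zero set is in terms of analytic capacity.\\
\textbf{Problem 2}. Does \eqref{L} alone imply that the zero set of a nontrivial series in $\BB(\eps)$ has length zero?

The proof of Proposition \ref{key} uses that polar sets in the plane are detected by the Dirichlet integral.\\
\textbf{Problem 3}. Does Theorem \ref{thmA} hold for rational functions on a domain in $\CC^N$, with ``pluripolar'' in place of ``polar''?

\end{document}
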